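\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\wt}{\operatorname{wt}}

\title{Exact Matching of Random Graphs in Nearly Linear Time\\ and Past Otter's Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

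\begin{document}
\maketitle

\begin{abstract}
We study exact recovery of the latent matching between two $G(n,p)$ graphs with edge correlation $\rho$, at every density $p\le1/2$ above the information-theoretic threshold. Let $\alpha\approx0.338$ be Otter's constant. For $\rho^2\ge\alpha+\eps$, we recover the matching in time $n^2p\,(\log n)^{O(1)}$, which is nearly linear in the number of edges. We also show that polynomial time suffices at the threshold $\rho^2=\alpha$ and in a window below it. With $L=\log n/\log(np)$, it is enough that $\rho$ be bounded away from zero and that $\rho^2\ge\alpha-(C+c\log^2L)/L^2$, where $c>0$ is absolute and $C$ is any constant. For average degree $n^{o(1)}$, earlier polynomial-time algorithms required $\rho^2$ to exceed $\alpha$ by a constant.
\end{abstract}

\tableofcontents

\section{Introduction}

In \emph{graph matching}, one is given two graphs and looks for the bijection between their vertex sets under which they agree best. The task contains graph isomorphism and is hard in the worst case. When the graphs are noisy copies of one random graph, the planted bijection can often be found efficiently. Mao, Rudelson and Tikhomirov \cite{MRT} were the first to find it exactly when a constant fraction of the edges is corrupted. Later work tied the tolerable amount of noise to \emph{Otter's constant} $\alpha\approx0.338$, the reciprocal of the growth rate of the number of unlabeled trees.

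This paper improves both the running time and the correlation threshold. Above Otter's threshold, matching turns out to cost little more than reading the input. Moreover, polynomial-time matching remains possible at the threshold and slightly below it.

\subsection{The correlated Erd\H{o}s--R\'enyi graph model}

Let $0<p\le1/2$ and $p<s\le1$. Sample a parent graph $G(n,p/s)$ on $[n]$, and form $G$ and $G'$ by keeping each of its edges with probability $s$, independently in the two graphs \cite{PG}. Both are $G(n,p)$ graphs. A pair of vertices is an edge of both with probability $ps$, and the correlation of the two edge indicators is
\[
\rho=\frac{s-p}{1-p}\le s .
\]
The noise parameter of \cite{MRT} is $1-s$ in this notation. Each vertex $u$ of $G'$ is then renamed $\pi(u)$, for an unknown permutation $\pi$. The goal is to find $\pi$ from $G$ and the renamed graph. The parameters $p$ and $s$ are known.

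\subsection{Prior work and our contributions}

Exact recovery is impossible when $nps\le(1-\eps)\log n$; see \cite{CK,WXY}. We therefore assume
\begin{equation}\label{eq:IT}
nps\ge(1+\eps)\log n .
\end{equation}
Table~\ref{tab} lists the efficient algorithms that tolerate constant noise. Throughout, we write
\[
d:=np,\qquad L:=\frac{\log n}{\log d},
\]
so that $L$ is roughly the distance between two typical vertices.

\begin{table}[h]
\centering
\caption{Conditions for exact matching, in addition to \eqref{eq:IT}}\label{tab}
\smallskip
\begin{tabular}{|c|c|c|}
\hline
 & Condition & Time\\ \hline
\cite{MRT} & $d\le n^{1/(C\log\log n)}$, $s$ close to $1$ & $n^{2+o(1)}$\\ \hline
\cite{MWXY} & $\rho^2\ge\alpha+\eps$ & $n^{C(\eps)}$\\ \hline
\cite{DL} & $d\ge n^{\eps}$, $\rho\ge\eps$ & $n^{C(\eps)}$\\ \hline
\cite{CWY} & $d\le(\log n)^{O(1)}$, $\rho^2\ge\alpha+\eps$ & $n^{2+o(1)}$\\ \hline
Theorem~\ref{thm:A} & $\rho^2\ge\alpha+\eps$ & $nd\,(\log n)^{C(\eps)}$\\ \hline
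Theorem~\ref{thm:B} & $\rho\ge1/C$, $\rho^2\ge\alpha-(C+c\log^2L)/L^2$ & $n^{O(1)}$\\ \hline
\end{tabular}
\end{table}

Mao, Wu, Xu and Yu \cite{MWXY} handle every fixed $\rho^2>\alpha$ at all densities, with an exponent in the time bound that blows up near $\alpha$. Cheng, Wang and Ying \cite{CWY}, building on \cite{CWY0}, bring the time down to $n^{2+o(1)}$ for polylogarithmic degrees. Ding and Li \cite{DL} allow any constant correlation when the degree is a power of $n$. For $d=n^{o(1)}$, none of these results reaches $\rho^2=\alpha$. There is a reason for this: by a theorem of Ganassali, Massouli\'e and Semerjian \cite{GMS}, when $s^2\le\alpha$ no comparison of two tree neighborhoods has both vanishing type I error and nonvanishing power.

\subsection{Main results}

Graphs are given by adjacency lists, and arithmetic operations have unit cost.

\begin{theoremIntro}[Nearly linear time]\label{thm:A}
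For every $\eps>0$ there are a constant $C$ and a randomized algorithm with running time $O(n^2p\,(\log n)^{C})$ that outputs $\pi$ with probability $1-o(1)$ whenever \eqref{eq:IT} holds and $\rho^2\ge\alpha+\eps$.
\end{theoremIntro}

\begin{theoremIntro}[At and below Otter's threshold]\label{thm:B}
There is an absolute constant $c>0$ with the following property. For all $\eps>0$ and $C\ge1$, there is a randomized polynomial-time algorithm that outputs $\pi$ with probability $1-o(1)$ whenever \eqref{eq:IT} holds and
\begin{equation}\label{eq:window}
\rho\ge\frac1C,\qquad \rho^2\ge\alpha-\frac{C+c\log^2L}{L^2}.
\end{equation}
\end{theoremIntro}

If \eqref{eq:IT} is weakened to $np\ge\log n$, the same proofs give a permutation that agrees with $\pi$ on $n-o(n)$ vertices.

Theorem~\ref{thm:A} covers all the parameters in the main theorem of \cite{MRT}, although we do not track the rate at which the failure probability vanishes. For polylogarithmic degrees it reduces the time from $n^{2+o(1)}$ to $n(\log n)^{O(1)}$.

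Theorem~\ref{thm:B} includes $\rho^2=\alpha$ at every density. When $L$ is bounded, a large $C$ makes the second condition in \eqref{eq:window} vacuous, and we recover the theorem of \cite{DL}. Thus the ranges of \cite{MWXY} and \cite{DL} are parts of a single, larger region.

The window closes as $L\to\infty$, and we do not treat a fixed $\rho^2<\alpha$ with $d=n^{o(1)}$. Low-degree calculations \cite{DDL} suggest that this case is computationally hard. We prove no lower bound, and we do not know whether the width $(\log L/L)^2$ is optimal.

\subsection{Notation}

Our algorithms are invariant in distribution under renaming of vertices, so the analysis assumes that $\pi$ is the identity. We always assume that $n$ is large, $d\ge\log n$, and $\rho$ is bounded below by a positive constant. ``With high probability'' means with probability $1-o(1)$. All degrees are at most $8d$ with high probability, and the algorithms stop otherwise. We write $\cN_G(u)$ for the set of neighbors of $u$, and $G_e$ for the indicator that $e$ is an edge of $G$. Put
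\[
\sigma^2:=p(1-p),\qquad D:=n\sigma^2\in[d/2,d],\qquad \chi_e:=\frac{G_e-p}{\sigma},\qquad \chi'_e:=\frac{G'_e-p}{\sigma}.
\]
These variables are centered, have unit variance, are bounded by $1/\sigma$, and satisfy $\E\chi_e\chi_e'=\rho$.

Let $\sT(x)=\sum_\beta x^{|\beta|}$, where $\beta$ runs over unlabeled rooted trees and $|\beta|$ counts vertices. We use the following facts from \cite{Otter}; see also \cite[Section~VII.5]{FS}. The number of such trees on $N$ vertices is of order $\alpha^{-N}N^{-3/2}$. Moreover, $\sT(\alpha)=1$ and $1-\sT(x)=O(\sqrt{\alpha-x})$ as $x\uparrow\alpha$. Hence there is an absolute constant $C_0$ with
\begin{equation}\label{eq:otter}
\sT(x)\ge\exp\big(-C_0\sqrt{\alpha-x}\big),\qquad \alpha/2\le x\le\alpha .
\end{equation}
We prove Theorem~\ref{thm:B} with $c=1/(64C_0^2)$.

\section{Algorithms and theoretical guarantees}

\subsection{Pair tests}

A \emph{pair test} accepts or rejects each pair $(u,u')$ formed by a vertex of $G$ and a vertex of $G'$. A vertex $u$ is \emph{reliable} if $(u,u')$ is accepted exactly when $u'=u$. The test \emph{succeeds} if, with high probability, all but $o(n)$ vertices are reliable.

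Our tests may use $K\ge0$ \emph{seeds} $z_1,\dots,z_K$, which are fixed vertices whose partners are known. They also use a fixed set $V$ of at least $n-(\log n)^2$ other vertices. All remaining vertices are deleted. Set
\[
J:=\lceil5\log n/\log\log n\rceil .
\]
We split $V$ into classes $V_1,\dots,V_J$ in $G$, and into classes $V'_1,\dots,V'_I$ in $G'$, by independent uniform labels. The number $I$ depends on the test. We say that a vector $\xi\in\R^{V\setminus\{u\}}$ \emph{points to} $u$ if
\begin{equation}\label{eq:point}
\sum_{w\in V_j\setminus\{u\}}\chi_{uw}\xi_w>(\log n)\|\xi\|_2
\end{equation}
holds for at least $J/2$ indices $j$.

\begin{lemma}\label{lem:point}
Suppose that $\xi$ is determined by the pairs not containing $u$, in both graphs, and by the internal randomness of the algorithm. Then $\xi$ points to $u$ with conditional probability at most $n^{-4}$, given these data.
\end{lemma}
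\begin{proof}
The $J$ events \eqref{eq:point} are conditionally independent. By Chebyshev's inequality, each has probability at most $(\log n)^{-2}$. The probability in question is thus at most $2^J(\log n)^{-J}\le n^{-4}$.
\end{proof}

\subsection{Templates and vertex signatures}

A \emph{template} is a rooted tree in which some leaves are \emph{pinned}, that is, labeled by elements of $[K]$. Isomorphisms must preserve the root and the labels.

\begin{defi}\label{def:adm}
Let $\cH$ be a family of $k$ non-isomorphic templates, each with $N$ edges and $m$ pinned leaves. We call $\cH$ \emph{admissible} if the following hold for some integer $r\ge1$.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Every vertex of depth less than $r$ has exactly one child. The first $r$ edges form the \emph{stem}.
\item\label{T2} If $m\ge1$, then $r=1$ and there is $h$ with $D^{h-1}\ge n$ such that every pinned leaf has depth at least $h$, and the last $h$ edges on the path from the root to it lie on no path from the root to another pinned leaf.
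\item\label{T3} With $\Theta:=\min(n,D^r)$, we have
\[
(\log n)^{12}\rho^{-2N}\le k\le N^N,\qquad N^{36N}\le\Theta,\qquad N\le D(\log\log n)^{3/2}/\log n .
\]
\end{enumerate}
\end{defi}

Condition~\ref{T3} implies that $N\to\infty$ and $N\le\log n$. A \emph{copy} of $H\in\cH$ at $u\in V$ is an edge set obtained by mapping the unpinned vertices injectively into $V$, the root to $u$, and each leaf labeled $a$ to $z_a$. A copy and its root determine $H$. Let $M_H$ be the number of copies at a given vertex, and write $\chi_S=\prod_{e\in S}\chi_e$.

To count copies quickly, we use color coding \cite{AYZ}. Color $V$ uniformly with $N+1$ colors, and repeat this $\lceil20e^{N+1}(N+2)\log n\rceil$ times independently. Let $c_S$ be the fraction of colorings in which the unpinned vertices of $S$ receive distinct colors, divided by the probability of that event. This probability is at least $e^{-N-1}$. By Chernoff's inequality and a union bound over vertex sets, with high probability $c_S\in[1/2,2]$ for all $S$. Define $c'_S$ likewise in $G'$.

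Take $I:=\max(2,\lceil N/\log\log n\rceil)$. The \emph{signatures} $X_j(u),X'_i(u')\in\R^{\cH}$ are
\[
X_j(u)_H:=M_H^{-1/2}\sum_Sc_S\chi_S,\qquad X'_i(u')_H:=M_H^{-1/2}\sum_Sc'_S\chi'_S .
\]
The first sum is over copies of $H$ at $u$ in which the child of the root lies in $V_j$. The second is over copies at $u'$ with no non-root vertex in $V'_i$. The \emph{signature test} accepts $(u,u')$ if, for every $i\in[I]$, at least $J/2$ indices $j$ satisfy
\begin{equation}\label{eq:sigtest}
\langle X_j(u),X'_i(u')\rangle>3(\log n)\|X'_i(u')\|_2 .
\end{equation}

For one coloring and one template, the sums over colorful embeddings are computed for all roots at once, by dynamic programming over subtrees and sets of colors. This takes $e^{O(N)}$ entrywise operations and multiplications by the matrix $(\chi_{xy})$. That matrix is sparse up to a rank-one term, so each multiplication costs $O(nd)$. Dividing by the number of automorphisms turns embeddings into copies. All signatures are therefore found in time $ke^{O(N)}nd(\log n)^{O(1)}$, after which each test costs $O(IJk)$.

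\begin{theorem}[Signature test]\label{thm:sig}
The signature test succeeds for every admissible family.
\end{theorem}

\begin{prop}[Admissible families]\label{prop:fam}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rho^2\ge\alpha+\eps$, there is an admissible family with $K=0$, $N=O(\log\log n)$ and $k\le4^N$.
\item If \eqref{eq:window} holds and $L\le(\log n)^{1/4}$, there is an admissible family with $K=O(L)$.
\end{enumerate}
The families can be listed in polylogarithmic and polynomial time, respectively.
\end{prop}

For larger $L$, the templates needed near the threshold become too large for this method. We then use a second test, defined in Section~\ref{s:paths}.

\begin{theorem}[Path test]\label{thm:path}
Suppose that $L\ge(\log n)^{1/4}$ and $s^2\ge\alpha-(\log L/(4C_0L))^2$. Then there is a polynomial-time pair test with $K=\lceil L\rceil$ seeds that succeeds.
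\end{theorem}

\subsection{Almost exact matching}

Testing all pairs would take quadratic time. Algorithm~\ref{alg:grow} spreads outward from a single vertex instead.

\begin{algorithm}[ht]
\caption{\texttt{GrowMatching}}\label{alg:grow}
\begin{algorithmic}[1]
\State form $G_1$ by keeping each edge of $G$ with probability $(\log n)/d$
\State pick a uniform vertex $w_0$, and test $(w_0,u')$ for every $u'$
\State if some $u'$ is accepted, set $g(w_0)\gets u'$ and put $w_0$ in a queue
\While{the queue is nonempty}
\State remove a vertex $w$ from the queue
\For{each $u\in\cN_{G_1}(w)$ at which $g$ is undefined}
\State test $(u,u')$ for every $u'\in\cN_{G'}(g(w))$
\State if some $u'$ is accepted, set $g(u)\gets u'$ and put $u$ in the queue
\EndFor
\EndWhile
\State discard the values of $g$ taken more than once, and extend $g$ to a permutation
\end{algorithmic}
\end{algorithm}

\begin{prop}\label{prop:grow}
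If the pair test succeeds, then with high probability Algorithm~\ref{alg:grow} makes $O(nd\log n)$ tests and outputs a permutation with $o(n)$ errors.
\end{prop}
\begin{proof}
With high probability $G_1$ has $O(n\log n)$ edges, and each leads to $O(d)$ tests. A reliable vertex is never matched incorrectly. If a reliable vertex is matched, then so are all its reliable neighbors in $G_1\cap G'$.

The graph $G_1\cap G'$ is an Erd\H{o}s--R\'enyi graph with mean degree about $s\log n\to\infty$. Fix $\gamma>0$. By a union bound, with high probability any two disjoint sets of at least $\gamma n$ vertices are joined by an edge. Hence deleting any $o(n)$ vertices leaves a component with $n-o(n)$ vertices. We delete the unreliable ones. With high probability $w_0$ lies in the large component, and then the whole component is matched correctly. The last line creates only $o(n)$ further errors.
\end{proof}

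\subsection{Exact matching}

The \emph{overlap} of a permutation $g$ is the number of edges $e$ of $G$ such that $g(e)$ is an edge of $G'$. The next two statements are proved in Section~\ref{s:exact}.

\begin{prop}[Selection]\label{prop:select}
Consider any list of permutations, possibly depending on the graphs, that with high probability contains one with $o(n)$ errors. Then with high probability a member of the list with the largest overlap has $o(n)$ errors.
\end{prop}

\begin{prop}[Refinement]\label{prop:refine}
Assume \eqref{eq:IT}. There is an algorithm running in time $O(nd\log^3n)$ that, with high probability, turns a permutation with $o(n)$ errors into $\pi$. The input permutation may depend on the graphs.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Use the signature test with the family of Proposition~\ref{prop:fam}(a), for which $ke^{O(N)}=(\log n)^{O(1)}$. Then apply Propositions~\ref{prop:grow} and~\ref{prop:refine}.
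\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $L\le(\log n)^{1/4}$, use the signature test with the family of Proposition~\ref{prop:fam}(b). It takes polynomial time, since $N^{36N}\le n$. Otherwise use Theorem~\ref{thm:path}, whose hypothesis follows from \eqref{eq:window} for large $n$ because $s\ge\rho$. In both cases we need $K=O(L)$ seeds.

Pick a random vertex $v$ of $G$. Enumerate all vertices $v'$ of $G'$, all $K$-tuples of distinct neighbors of $v$ in $G$, and all $K$-tuples of distinct neighbors of $v'$ in $G'$. The number of guesses is at most
\[
n(8d)^{2K}\le n^{1+4K/L}=n^{O(1)} .
\]
For each guess, delete $v$ and $v'$ for the purposes of the test, treat the two tuples as matched seeds, and run Algorithm~\ref{alg:grow}.

The vertex $v$ has $\mathrm{Binomial}(n-1,ps)$ neighbors in $G\cap G'$. Since $K=O(\log n/\log\log n)$, with high probability it has at least $K$ of them. Consider the guess in which $v'=v$ and both tuples consist of the first $K$ such neighbors. It depends only on pairs containing $v$, so it is independent of everything the test examines. This guess therefore yields a permutation with $o(n)$ errors. Propositions~\ref{prop:select} and~\ref{prop:refine} finish the proof.
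\end{proof}

\subsection{Further related work}

Signed tree counts, their evaluation by color coding, and the use of a path below the root to suppress dependence all come from \cite{MWXY}. The trees there have $\Theta(\log n)$ edges, whereas $O(\log\log n)$ edges suffice for Theorem~\ref{thm:A}. Comparing two vertices through their neighbors, with the vertices themselves removed, is the principle of the dangling-tree tests of \cite{GM,GLM}. Growing a matching along edges is familiar from percolation matching \cite{YG}, and exhaustive search for seeds appears in \cite{MX,DL}.

Section~\ref{s:weights} starts from the diagonalization of the tree likelihood ratio in \cite{GMS}. The sums over long paths in Section~\ref{s:paths} resemble the path statistics used for community detection \cite{Mas,MNS}. Our refinement step is a subsampled variant of the one in \cite{MRT}.

\section{Overview of the analysis}

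This section is informal. A signed count of a tree with $N$ edges has correlation $\rho^N$ across the two graphs, so $k$ such counts have total squared correlation $k\rho^{2N}$. Section~\ref{s:sig} shows that a polylogarithmic total is enough. For any wrong pair $(u,u')$, one class $V'_i$ contains $u$, and the corresponding signature of $u'$ ignores every edge at $u$. Lemma~\ref{lem:point} then gives a polynomially small error probability. As a result, we need only fourth moments of small tree counts.

When $\rho^2\le\alpha$, trees alone give a bounded total. We therefore add paths of length about $L$ that end at seeds, with arbitrary trees hanging from their vertices. Each step of such a path contributes a factor $\sT(\rho^2)$, which equals $1$ at the threshold. With $K$ seeds, the total is about $K\sT(\rho^2)^L$. A seed adjacent to a known pair costs a factor $d^{O(1)}$ to guess, rather than $n$, so $K\asymp L$ seeds are affordable. By \eqref{eq:otter}, the total then remains large as long as $L\sqrt{\alpha-\rho^2}$ is at most a small multiple of $\log L$.

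For small $L$, these decorated paths are templates. For large $L$, we sum the hanging trees into one weight per path vertex. Section~\ref{s:weights} controls the tail of this weight, and Section~\ref{s:paths} analyzes the resulting sum over paths.

\section{Signatures of correct and wrong pairs}\label{s:sig}

Fix an admissible family and a vertex $u\in V$. We condition on colorings for which all $c_S,c'_S$ lie in $[1/2,2]$. We also condition on partitions for which every $|V_j\cap V'_i|$ is within a factor $1\pm n^{-1/4}$ of its mean. Both events hold with high probability.

\subsection{Overlaps of four copies}

Consider copies $S_1,\dots,S_4$ at $u$ of templates $H_1,\dots,H_4$. An \emph{element} is an edge of their union, or a vertex of their union lying in $V\setminus\{u\}$. Let $\mult(x)$ be the number of copies containing the element $x$.

The quadruple is \emph{closed} if every edge, and hence every element, has multiplicity at least two. Its weight is $\wt:=\prod_e\sigma^{2-\mult(e)}$. Suppose each $S_a$ is evaluated in either $\chi$ or $\chi'$. Then the expected product is zero if the quadruple is not closed, and has absolute value at most $\wt$ otherwise.

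For $0\le b<r$, the quadruple is \emph{$b$-paired} if it consists of two copies, each taken twice, that share their first $b$ edges and no further vertex of $V$.

\begin{lemma}\label{lem:four}
The sum of $\wt\cdot\prod_aM_{H_a}^{-1/2}$ over closed quadruples that are not $b$-paired for any $b<r$ is at most $N^{10N}\Theta^{-1/2}$.
\end{lemma}
\begin{proof}
Put $\omega(x)=n$ for a vertex and $\omega(x)=\sigma^2$ for an edge. For a set of elements, let $\omega$ be the product of these values.

We first bound $\omega$ on subforests of a template. A component with $e$ edges and $t$ pinned leaves contributes $D^en^{-t}$ if it contains the root, and $D^en^{1-t}$ otherwise. If $t\ge2$, or if $t\ge1$ and the root is present, then \ref{T2} gives $e\ge th$, and the contribution is at least $D^t$. In the remaining cases the contribution is $D^e$ or $D^en$. So every subforest has $\omega\ge1$. Moreover, $\omega\ge\Theta$ if the subforest contains the stem, or has a component with an unpinned vertex but without the root.

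Now group the quadruples of embeddings by the pattern of coincidences among their vertices. There are at most $(4N)^{4N}$ patterns, and a pattern with $v$ vertices in $V\setminus\{u\}$ has at most $n^v$ realizations. Also $M_H\ge n^{N-m}/(2N!)$. Hence a closed pattern contributes at most $(2N!)^2$ times
\[
n^{v-2(N-m)}\wt=\prod_x\omega(x)^{1-\mult(x)/2}=\big(\omega(F_a)\,\omega(F_a')\big)^{-1/2}\le\omega(F_a)^{-1/2}.
\]
Here $a\in[4]$ is arbitrary, $F_a$ consists of the elements of $S_a$ of multiplicity at least three, and $F'_a$ is the intersection of the other three copies. The middle identity holds because an element of multiplicity three lies in exactly one of $F_a,F'_a$, and an element of multiplicity four lies in both. Each of these sets is a subforest of a single template. Since $(2N!)^2(4N)^{4N}\le N^{10N}$, it remains to find $a$ with $\omega(F_a)\ge\Theta$.

Let $b\le r$ be the number of initial stem edges common to all four copies. If $b=r$, then $F_1$ contains the stem. If $b<r$, each copy has exactly one further edge at the end of the common segment. These edges are not all equal, so each has multiplicity exactly two. If some vertex of $V$ outside the common segment has multiplicity at least three, it therefore lies in a component of some $F_a$ without the root, and we are done.

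Otherwise all those vertices have multiplicity two. Each edge outside the segment then belongs to the same two copies as its endpoints in $V$ outside the segment. The part of a template below the segment is connected, so the copies coincide in pairs. The quadruple is thus $b$-paired.
\end{proof}

\subsection{Correct pairs}

\begin{lemma}\label{lem:true}
The pair $(u,u)$ is accepted with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Fix $i,j$, and put $U=\langle X_j(u),X'_i(u)\rangle$. For every template, the fraction of its copies that appear in both signatures is the same number
\[
\beta=(1+o(1))J^{-1}(1-1/I)^{N-m}\ge(\log n)^{-3}.
\]
Thus $\mu:=\E U$ lies between $\beta k\rho^N/4$ and $4\beta k\rho^N$.

Expand $\E U^2$ over quadruples $(S_1,S_1',S_2,S_2')$, with the primed copies evaluated in $G'$. There are four kinds of closed quadruples.
\begin{itemize}
\item The $0$-paired ones with $S_1=S_1'$ and $S_2=S_2'$ contribute at most $\mu^2$.
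\item A $b$-paired one with $S_1=S_1'$, $S_2=S_2'$ and $b\ge1$ has expected product at most $\rho^{2N}(\rho\sigma)^{-2b}$. Among the copies of a template that appear in both signatures, the fraction with $b$ prescribed first edges is at most $J(3/n)^b$. The total is $O(\mu^2J)\sum_{b\ge1}(3/(\rho^2D))^b=O(\mu^2J/D)$.
\item The other two ways of pairing force all four templates to be equal. They contribute $O(k)\sum_{b\ge0}(2/D)^b=O(k)$.
\item By Lemma~\ref{lem:four} and \ref{T3}, the rest contribute at most $16k^2N^{10N}\Theta^{-1/2}=o(1)$.
\end{itemize}
Using $k\rho^{2N}\ge(\log n)^{12}$, we obtain
\[
\mu\ge\tfrac14\sqrt k\,(\log n)^3,\qquad \Var(U)/\mu^2=O\big(J/D+(\log n)^{-6}\big)=o(1/I).
\]
The last step uses the third inequality in \ref{T3}.

By orthogonality, $\E\|X'_i(u)\|_2^2\le4k$. So $\|X_i'(u)\|_2\le\sqrt k\log n$, except with probability $4/\log^2n=o(1/I)$. It follows that \eqref{eq:sigtest} fails with probability $o(1/I)$. Apply Markov's inequality to the number of failing indices $j$, and take a union bound over $i$.
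\end{proof}

\subsection{Wrong pairs}

For a copy $S$, let $S^-$ be $S$ without its first edge. Define $Y(w)\in\R^{\cH}$ by $Y(w)_H=M_H^{-1/2}\sum_Sc_S\chi_{S^-}$, where the sum is over copies of $H$ at $u$ with first edge $uw$. Then
\[
X_j(u)=\sum_{w\in V_j\setminus\{u\}}\chi_{uw}Y(w),
\]
and $Y(w)$ involves no pair containing $u$. Let $\Sigma=\sum_wY(w)Y(w)^{\top}$.

\begin{lemma}\label{lem:cov}
With probability $1-o(1)$, we have $\|\Sigma\|_{\rm op}\le5$.
\end{lemma}
\begin{proof}
The matrix $\E\Sigma$ is diagonal, with entries at most $4$. The variance of an entry of $\Sigma$ is a weighted sum of covariances between $\chi_{S_1^-}\chi_{S_2^-}$ and $\chi_{S_3^-}\chi_{S_4^-}$. Here $S_1,S_2$ have the same first edge, and so do $S_3,S_4$. Such a covariance vanishes unless the quadruple is closed, and is at most $2\wt$ in absolute value.

For a $0$-paired quadruple, the two products are independent. For a $b$-paired one with $b\ge1$, the omitted first edge has multiplicity four, so the bound improves to $2\sigma^2\wt$. These quadruples contribute $O(\sigma^2)\sum_{b\ge1}(2/D)^b=O(1/n)$. By Lemma~\ref{lem:four} and \ref{T3},
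\[
\E\|\Sigma-\E\Sigma\|_F^2=O\big(k^2/n+k^2N^{10N}\Theta^{-1/2}\big)=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sig}]
Let $u'\ne u$, and let $V'_i$ be the class containing $u$. The vector $x=X_i'(u')$ involves no pair containing $u$. Neither does the vector $\xi$ given by $\xi_w=\langle Y(w),x\rangle$. If $\|\Sigma\|_{\rm op}\le5$, then $\|\xi\|_2\le3\|x\|_2$, so acceptance of $(u,u')$ forces $\xi$ to point to $u$.

By Lemmas~\ref{lem:point} and~\ref{lem:cov}, the probability that some wrong pair $(u,u')$ is accepted is at most $o(1)+n^{-3}$. Together with Lemma~\ref{lem:true}, this shows that the expected number of unreliable vertices is $o(n)$.
\end{proof}

\subsection{Two families of templates}

\begin{proof}[Proof of Proposition~\ref{prop:fam}]
(a) Let $N=\lceil C_1\log\log n\rceil$ and $r=\lceil36N\log N/\log D\rceil$. Since $D\ge(\log n)/2$, we have $r=o(N)$. Take all templates obtained by attaching a rooted tree with $N-r$ edges to the end of a stem with $r$ edges. Then $k\le4^N$ and $k\rho^{2N}=(\rho^2/\alpha)^Ne^{-o(N)}$. The latter is at least $(\log n)^{12}$ if $C_1=C_1(\eps)$ is large. The other conditions are immediate.

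(b) The constants in this part depend only on $C$. Put
\[
h=\lceil\log n/\log D\rceil+1\in[L,4L],\qquad x=\min\big(\rho^2,\ \alpha(1-1/(4L^2))\big).
\]
The number $x$ is bounded below, and $\alpha-x\le(C+1+c\log^2L)/L^2$. We claim that $\sT(x)^h\ge c_1L^{-1/2}$ for a constant $c_1>0$. For large $L$, this follows from \eqref{eq:otter} and $4C_0\sqrt c=1/2$. For bounded $L$, it follows from $\sT(x)\ge x$.

A \emph{leg} is a path $y_0y_1\cdots y_h$ in which $y_h$ is pinned and an arbitrary rooted tree is attached at each of $y_1,\dots,y_{h-1}$. Give a graph with $e$ edges the mass $x^e$. The total mass of all legs is $Kx\sT(x)^{h-1}$. Since $\sT(\alpha)=1$, the legs with more than $M$ edges have mass at most
\[
K(x/\alpha)^M\le K\exp(-M/(4L^2)).
\]
For $M=\lceil C_2L^2\log(2L)\rceil$ with $C_2$ large, this is at most half of the total. So for $K=\lceil C_3L\rceil$ with $C_3$ large, the legs with at most $M$ edges have mass at least $\exp(1)/x$.

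Let $m=\lceil14\log\log n\rceil$. Take a path $x_0x_1\cdots x_m$ rooted at $x_0$, and glue one such leg at each of $x_1,\dots,x_m$. The pinned leaves have distinct depths, so different sequences of legs give non-isomorphic templates. Conditions \ref{T1} and \ref{T2} hold with $r=1$.

These templates have total mass at least $\exp(m)\ge(\log n)^{14}$. Each has at most $m(M+1)\le(\log n)^{0.6}$ edges. By the pigeonhole principle, for some $N\le(\log n)^{0.6}$ the number $k$ of those with $N$ edges satisfies $k\rho^{2N}\ge kx^N\ge(\log n)^{12}$. Since $N\ge mL\ge4(K+1)$, we have $k\le4^N(K+1)^N\le N^N$. Finally, $\log D\ge(\log n)^{3/4}/2$, which gives the rest of \ref{T3}.

In both parts, the family is listed by enumerating labeled plane trees and removing duplicates.
\end{proof}

\section{Weights on pairs of Galton--Watson trees}\label{s:weights}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm:path}. We first thin both graphs independently, so that
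\[
s^2=\alpha-\big(\log L/(4C_0L)\big)^2 .
\]
This multiplies $p$ by a factor in $[1/2,1]$. From now on $p,s,d,\sigma,\rho,\chi$ refer to the thinned graphs, while $L$ keeps its value. Thus $(\log n)/2\le d\le n^{o(1)}$ and $\rho\ge1/2$, and with high probability all degrees are at most $16d$. Set
\[
\eta=10^{-4},\quad \ell=\Big\lceil(1+\eta)\frac{\log n}{\log d}\Big\rceil,\quad R=\Big\lfloor\eta\frac{\log n}{\log d}\Big\rfloor,\quad \Lambda=\frac{d^\ell}{n},\quad Z=\frac{\sT(s^2)}{s^2}.
\]
Then $\ell\le2L$, $\eta L/2\le R\le L$, $n^\eta\le\Lambda\le n^{\eta+o(1)}$ and $1\le Z<3$. Any constant raised to the power $\ell$ is $n^{o(1)}$. By \eqref{eq:otter},
\begin{equation}\label{eq:gain}
(s^2Z)^\ell\ge L^{-1/2}.
\end{equation}

Let $\cX_t$ be the set of unlabeled rooted trees of height at most $t$. An element of $\cX_{t+1}$ is a finite multiset of elements of $\cX_t$. The Galton--Watson law $\nu_{t+1}$ is that of a Poisson process with intensity $d\cdot\nu_t$. Put $Q_t=\nu_t\otimes\nu_t$.

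The correlated law $P_{t+1}$ is defined recursively from $P_0=Q_0$. Take a Poisson process of pairs with intensity $sd\cdot P_t$. Give the first coordinates to the first tree and the second coordinates to the second tree. Then add to each tree an independent Poisson process with intensity $(1-s)d\cdot\nu_t$. We write $P=P_R$ and $Q=Q_R$.

\begin{prop}\label{prop:W}
There is a function $W:\cX_R^2\to[0,\infty)$, computable in polynomial time on trees with degrees at most $16d$, such that
\[
\E_QW^2\le Z,\qquad Z_1:=\E_PW\ge\max\big(1,Z-O(1/R)\big),\qquad \E_P[W\log_+W]=o(\log d).
\]
\end{prop}

\subsection{Construction}

We use multiple Poisson integrals; see \cite[Chapters~12 and~18]{LP}. For a function $f$ on $\cX_t^k$ and a tree in $\cX_{t+1}$, define
\begin{equation}\label{eq:Ik}
I_k(f)=\sum_{S\subset[k]}(-d)^{k-|S|}\sum_{(x_i)_{i\in S}}\int f(x_1,\dots,x_k)\prod_{i\notin S}\nu_t(\mathrm dx_i),
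\end{equation}
where the $x_i$, $i\in S$, run over the subtrees at distinct children of the root. Integrals of different orders are orthogonal, and together they span $L^2(\nu_{t+1})$. For symmetric $f$, we have $\E I_k(f)^2=k!\,d^k\|f\|_2^2$.

Let $I'_k$ denote the same integral for the second tree. The Laplace functional of a Poisson process gives, for bounded $f$ and $g$ on $\cX_t$,
\[
\E_{P_{t+1}}\Big[e^{-d\int f}\prod_x(1+f(x))\cdot e^{-d\int g}\prod_y(1+g(y))\Big]=\exp\big(sd\,\E_{P_t}[f\otimes g]\big).
\]
The first factor on the left is $\sum_kI_k(f^{\otimes k})/k!$, and likewise for the second. Comparing coefficients and polarizing, we get for symmetric $f,g$
\begin{equation}\label{eq:covI}
\E_{P_{t+1}}[I_k(f)I'_l(g)]=\mathbf 1_{k=l}\,k!\,(sd)^k\,\E_{P_t^{\otimes k}}[f\otimes g].
\end{equation}

Define functions $f_\beta$ on $\cX_t$, for $\beta\in\cX_t$, by recursion on $t$, starting from the constant $1$. If the root of $\beta$ has subtrees $\beta_1,\dots,\beta_k$, let $f_\beta$ be $I_k(f_{\beta_1}\otimes\dots\otimes f_{\beta_k})$ normalized in $L^2$. By induction and \eqref{eq:covI}, these functions form an orthonormal basis, and $\E_{P_t}[f_\beta\otimes f_{\beta'}]=s^{|\beta|-1}\mathbf 1_{\beta=\beta'}$. This is the decomposition of \cite{GMS}:
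\begin{equation}\label{eq:LR}
\frac{\mathrm dP_t}{\mathrm dQ_t}=\sum_{\beta\in\cX_t}s^{|\beta|-1}f_\beta\otimes f_\beta,\qquad \Big\|\frac{\mathrm dP_t}{\mathrm dQ_t}\Big\|_{L^2(Q_t)}^2\le Z .
\end{equation}

Let $k_0=\lceil3\log_2L\rceil$. Let $W_t$ be the part of the sum in \eqref{eq:LR} over trees in which every vertex has at most $k_0$ children. Define the symmetric multilinear maps
\[
\Gamma_k(g_1,\dots,g_k)=\frac{(s/d)^k}{k!}\,(I_k\otimes I'_k)\Big(\prod_{i=1}^kg_i(x_i,y_i)\Big).
\]
Expanding in the basis shows that
\begin{equation}\label{eq:rec}
W_0=1,\qquad W_{t+1}=\sum_{k=0}^{k_0}\Gamma_k(W_t,\dots,W_t).
\end{equation}
We take $W=\max(W_R,0)$.

Integrating $W_t$ over either argument gives $1$. So \eqref{eq:Ik} and \eqref{eq:rec} express $W_{t+1}$ as a sum of at most $(Cd)^{2k_0}=n^{o(1)}$ explicit products of values of $W_t$ at pairs of subtrees. Trees of height $R$ with degrees at most $16d$ have at most $n$ vertices. Hence $W$ is computable in polynomial time.

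\subsection{The first two moments}

By \eqref{eq:LR}, both $\E_PW_R$ and $\E_QW_R^2$ equal $\sum s^{2(|\beta|-1)}$, summed over the retained trees. This sum lies between $1$ and $Z$. Taking the positive part can only increase the first expectation and decrease the second. It remains to show that the discarded trees have mass $O(1/R)$ when a tree $\beta$ is given the mass $\alpha^{|\beta|}$.

Let $\sT_t$ be the generating function of $\cX_t$, and let $a_t=1-\sT_t(\alpha)$ be the mass of trees of height greater than $t$. P\'olya's identity reads
\[
\sT_{t+1}(x)=x\exp\Big(\sum_{j\ge1}\sT_t(x^j)/j\Big),
\]
and it holds for $\sT$ as well. A tree of height greater than $t$ has at least $t+2$ vertices, so $(\sT-\sT_t)(\alpha^j)\le\alpha^{(j-1)(t+2)}a_t$. Dividing the two identities at $x=\alpha$ gives
\[
a_{t+1}\le1-\exp\big(-(1+2\alpha^{t+2})a_t\big).
\]
Since $1/(1-e^{-y})\ge1/y+1/2$ and $\prod_t(1+2\alpha^{t+2})<\infty$, we conclude that $a_R=O(1/R)$.

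Next,
\[
\sum_\beta\alpha^{|\beta|}2^{\deg(\text{root})}=\alpha\prod_\beta(1-2\alpha^{|\beta|})^{-1}<\infty,
\]
because $2\alpha<1$. So the trees whose root has more than $k_0$ children have mass $O(2^{-k_0})$. A tree with such a vertex at depth $j$ splits, along the path to that vertex, into $j$ arbitrary rooted trees and one tree of this kind. Since $\sT(\alpha)=1$, summing over $j\le R$ gives mass $O(R2^{-k_0})=O(1/R)$. This proves the first two assertions of Proposition~\ref{prop:W}.

\subsection{A moment of order above two}

All norms in this subsection are with respect to the laws $Q_t$. We use three standard results.
\begin{itemize}
\item \emph{The diagram formula} \cite[Chapter~12]{LP}. The expectation of a product of multiple integrals is a sum over partitions of their variables into blocks of size at least two, with no block containing two variables of the same integral. For each partition, the variables in a block are identified and integrated against the intensity.
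\item \emph{Finner's inequality} \cite{Fin}. Suppose each function $F_a$ depends on some of a family of independent variables. If $\sum1/q_a\le1$ for each variable, where the sum is over the functions that depend on it, then $\E\prod|F_a|\le\prod\|F_a\|_{q_a}$.
\item \emph{The multilinear Riesz--Thorin theorem} \cite[Theorem~4.4.1]{BL}. Suppose a multilinear map on complex functions has norm at most $M_0$ when all spaces are $L^2$, and at most $M_1$ when all are $L^4$. Then it has norm at most $M_0^{1-\tau}M_1^\tau$ when all are $L^q$, where $1/q=(1-\tau)/2+\tau/4$.
\end{itemize}

\begin{lemma}\label{lem:L4}
For $k\ge1$,
\[
\|\Gamma_k(g_1,\dots,g_k)\|_4\le(4k)^{2k}\prod_{i=1}^k\max\big(\|g_i\|_2,\ d^{-1/6}\|g_i\|_4\big).
\]
\end{lemma}
\begin{proof}
Apply the diagram formula to the fourth moment, separately for the two independent trees. There are at most $(4k)^{8k}$ pairs of partitions, and every block has size $2$, $3$ or $4$. Including the normalization $d^{-4k}$, each block $B$ carries a factor $d^{1-|B|/2}$. This is at most $d^{-|B|/6}$ if $|B|\ge3$.

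Among the $4k$ functions in the integrand, those with a variable in a block of size at least three thus each receive a factor $d^{-1/6}$. Apply Finner's inequality with exponent $4$ for these functions and exponent $2$ for the others.
\end{proof}

Define $\tau$ by $(46k_0^2)^\tau=1.1$, and let $q=4/(2-\tau)\ge2+\tau$. Note that $1/\tau=O(\log\log\log n)=o(\log d)$.

\begin{lemma}\label{lem:Lq}
There is an absolute constant $A$ such that $\|W_t\|_q\le A$ for all $t$.
\end{lemma}
\begin{proof}
We argue by induction on $t$, with $A\ge1$ chosen below. Let $E=\{|W_t|>d^{1/6}\}$, and write $W_t=w_1+w_2$ with $w_2=W_t\mathbf 1_E$. The induction hypothesis gives $\|w_2\|_2^2\le A^qd^{-\tau/6}=o(1)$.

View kernels as operators on $L^2(\nu_t)$. Then $W_t$ has operator norm $1$. So the singular values $\lambda_a$ of $w_1$ satisfy $\lambda_a\le1.1$ and $\sum_a\lambda_a^2\le3$. For $0\le j\le k$, consider the map
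\[
\Gamma_{k,j}(g_1,\dots,g_j):=\Gamma_k(w_1,\dots,w_1,g_1,\dots,g_j)
\]
on functions supported on $E$.

Let $\Pi_k$ be the projection onto symmetric $k$-tensors. By the isometry,
\[
\|\Gamma_k(g_1,\dots,g_k)\|_2=s^k\|\Pi_k(g_1\otimes\dots\otimes g_k)\Pi_k\|_{\rm HS}.
\]
We have $\Pi_k=\Pi_k(\Pi_{k-j}\otimes\mathrm{Id})$. Also, $\|\Pi_lw_1^{\otimes l}\Pi_l\|_{\rm HS}^2$ is the coefficient of $y^l$ in $\prod_a(1-y\lambda_a^2)^{-1}$. This product is bounded by an absolute constant at $y=0.7$. Since $s/\sqrt{0.7}\le0.7$, it follows that
\[
\|\Gamma_{k,j}(g_1,\dots,g_j)\|_2\le C_1\,0.7^{k-j}\prod_i\|g_i\|_2
\]
for an absolute constant $C_1\ge1$.

Next, $Q_t(E)\le3d^{-1/3}$, so $\|g\|_2\le2d^{-1/12}\|g\|_4$ for $g$ supported on $E$. Moreover, $\|w_1\|_2\le2$ and $\|w_1\|_4\le d^{1/6}$. Lemma~\ref{lem:L4} therefore yields
\[
\|\Gamma_{k,j}(g_1,\dots,g_j)\|_4\le(32k_0^2)^kd^{-j/12}\prod_i\|g_i\|_4,\qquad k\le k_0 .
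\]
Interpolate between these two bounds, using H\"older's inequality when $j=0$. By the choice of $\tau$,
\[
\|\Gamma_{k,j}(w_2,\dots,w_2)\|_q\le C_1\,1.1^k\,0.7^{k-j}\,(Ad^{-\tau/12})^j .
\]
Now \eqref{eq:rec}, the binomial theorem and $d^{-\tau}\to0$ give
\[
\|W_{t+1}\|_q\le C_1\sum_{k\ge0}\big(0.77+1.1Ad^{-\tau/12}\big)^k\le5C_1 .
\]
So $A=5C_1$ closes the induction.
\end{proof}

Finally, $\log_+y\le2y^{(q-2)/2}/(q-2)$. By \eqref{eq:LR}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:Lq},
\[
\E_P[W\log_+W]\le\sqrt Z\,\|W\log_+W\|_2=O(1/\tau)=o(\log d).
\]
This completes the proof of Proposition~\ref{prop:W}.

\section{Decorated paths}\label{s:paths}

\subsection{The path score}

In this section, a \emph{path} is a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_\ell)$ that ends at a seed and has all its other vertices in $V$. Suppose $\gamma$ lies in $G$ and $0<i<\ell$. The \emph{decoration} $x_i\in\cX_R$ is the tree of non-backtracking walks in $G$ of length at most $R$ that start at $\gamma_i$ and whose first step avoids $\gamma_{i\pm1}$. A path $\gamma'$ in $G'$ has decorations $y_i$, defined in the same way.

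For a tree $x$, put
\[
\varsigma(x)=\mathbf 1\{\text{the root of $x$ has at least $d$ children}\}-\Prob\{\mathrm{Poisson}(d)\ge d\}.
\]
This function is centered under $\nu_R$ and bounded by $1$. By the central limit theorem, $\E_P[\varsigma\otimes\varsigma]$ is bounded below by a positive constant.

Let $i_0=\lfloor\ell/2\rfloor$, $\zeta=10^{-8}$ and $W^*_i=\max(1,W(x_i,y_i))$. Define
\[
\Psi(\gamma,\gamma')=\varsigma(x_{i_0})\varsigma(y_{i_0})\prod_{0<i<\ell,\ i\ne i_0}W(x_i,y_i),
\]
provided that
\begin{equation}\label{eq:cut}
\prod_{i=1}^bW_i^*\le d^{\zeta b}\quad(b<i_0),\qquad \prod_{i=\ell-b}^{\ell-1}W_i^*\le d^{\zeta b}\quad(b<\ell-i_0).
\end{equation}
Otherwise put $\Psi=0$. Thus $|\Psi|\le n^{2\zeta}$ always.

The \emph{path score} $\Phi(w,w')$ is the sum of $\Psi(\gamma,\gamma')$ over paths $\gamma$ from $w$ in $G$ and $\gamma'$ from $w'$ in $G'$ that end at the same seed. Each graph has at most $K(16d)^\ell\le n^2$ paths, so $\Phi$ is computable in polynomial time. Put
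\[
\cV=K\Lambda^2Z^\ell,\qquad \kappa(w,w')=\mathbf 1\big\{\Phi(w,w')\ge L^{1/5}\sqrt{\cV}\big\}.
\]
The threshold is needed only up to a constant factor, and the first $L^3$ coefficients of $\sT$ determine it to that accuracy.

\begin{prop}\label{prop:weak}
Uniformly over $w\ne w'$ in $V$, we have $\E\kappa(w,w)=1-o(1)$ and $\E\kappa(w,w')\le(\log n)^{-9}$.
\end{prop}

\subsection{Moments of the score}

Let $\psi$ be the expectation of $\Psi$ when the pairs $(x_i,y_i)$ are independent with law $P$. Put $\mu=K\Lambda s^\ell\psi$.

\begin{lemma}\label{lem:psi}
There is an absolute constant $c_1>0$ such that $\psi\ge c_1Z_1^\ell$ and $\mu^2\ge c_1L^{1/2}\cV$.
\end{lemma}
\begin{proof}
Under the probability measure $W\,\mathrm dP/Z_1$, the variables $\log W_i^*$ are i.i.d.\ and nonnegative. Their mean is $o(\log d)$, by Proposition~\ref{prop:W}. For such variables $Y_i$, the maximal inequality gives
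\[
\Prob\Big\{\sup_b\,(Y_1+\dots+Y_b)/b>\lambda\Big\}\le\E Y_1/\lambda .
\]
So \eqref{eq:cut} holds with probability $1-o(1)$ under this measure, and $\psi=(1-o(1))\E_P[\varsigma\otimes\varsigma]Z_1^{\ell-2}$. We have $Z_1\le Z<3$ by \eqref{eq:LR}, which gives the first bound.

Since $\ell=O(R)$, the ratio $(Z_1/Z)^\ell$ is bounded below by a positive constant. Hence $\mu^2/\cV$ is at least a constant times $K(s^2Z)^\ell$, and \eqref{eq:gain} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
For $t\in\{1,2,200\}$, expand $\Phi(w,w')^t$ as a sum over tuples of $2t$ paths in the complete graph. Here $w=w'$ is allowed. A tuple is \emph{present} if each path lies in the graph assigned to it. Its term is a product of $t$ factors $\Psi$, so it is at most $n^{400\zeta}$ in absolute value.

We call $w$, $w'$ and the seeds \emph{terminals}. A tuple is \emph{regular} if no terminal is an interior vertex of a path, and any two distinct paths meet only in a common initial segment and a common final segment. Each of these segments may be empty and must have fewer than $\ell/4$ edges.

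\smallskip
\emph{Step 1: counting tuples.} Reveal the distinct paths one at a time. Call a vertex or an edge \emph{old} if it is a terminal or lies on an earlier path. Each step of a new path is of one of three types:
\begin{itemize}
\item it follows an old edge, with at most $4t$ choices;
\item it takes a new edge to a new vertex, with at most $n$ choices;
\item it takes a new edge to an old vertex, with $O(\log n)$ choices.
\end{itemize}
A new edge is present with probability at most $p$. So paths with $a$ new edges, of which $j$ are of the third type, multiply the expected number of present tuples by at most $n^{o(1)}d^a(O(\log n)/n)^j$. A path ends at a terminal, so $j\ge1$ unless $a=0$. Consequently,
\begin{equation}\label{eq:count}
\E\,\#\{\text{present tuples with $q$ distinct paths}\}\le n^{o(1)}\Lambda^q .
\end{equation}
If $j\ge2$, or if $1\le a\le3\ell/4$, the factor for that path is at most $n^{-1/5}$.

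For an irregular tuple, reveal the offending path or pair of paths first. A path with a terminal in its interior has $j\ge2$. Otherwise, consider the second path of the offending pair. It has $a\ge1$, since it differs from the first. If $j=1$, it consists of a common initial segment, a new part, and a common final segment, and irregularity forces $a\le3\ell/4$. In all cases we gain the factor $n^{-1/5}$. Since $\Lambda^{400}\le n^{0.04+o(1)}$, irregular tuples contribute $o(1)$ to the moment.

\smallskip
\emph{Step 2: passing to trees.} Fix a regular tuple with union $U$, and condition on its presence. From each vertex of $U$, explore both graphs to depth $R$ without using the edges of $U$. Outside an event of probability $1/n$, at most $n^{2\eta}$ vertices are reached. Each explored vertex has binomial numbers of new neighbors in $G$ only, in $G'$ only, and in both. Up to total variation distance $n^{2\eta-1+o(1)}$, these are independent Poisson variables with means $(1-s)d$, $(1-s)d$ and $sd$. The probability of any additional edge among the reached vertices is at most $n^{4\eta-1+o(1)}$.

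So, with probability at least $1-n^{-1/2}$, the exploration can be coupled with the \emph{ideal model}, in which independent pairs of trees with law $P$ are attached to the vertices of $U$. By \eqref{eq:count}, using the ideal model for all regular tuples changes the moment by $o(1)$.

In the ideal model, the decoration at a vertex of degree two in $U$ is just the attached tree. Only decorations at branch vertices of $U$ see other parts of $U$. Those vertices are more than $R$ steps away from level $i_0$. Hence, if some path occurs only once in the tuple, its factor $\varsigma$ is centered and independent of the rest of the term. The term then has mean zero.

Suppose next that every path occurs at least twice and some path occurs more often. Then there are at most $t-1$ distinct paths. By \eqref{eq:count}, such tuples contribute at most
\[
\Lambda^{t-1}n^{400\zeta+o(1)}=o(\cV^{t/2}).
\]

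\smallskip
\emph{Step 3: paired tuples.} There remain the regular tuples with $t$ distinct paths, each occurring twice. Let $b_1$ be the largest number of initial edges shared by two distinct paths, and $b_2$ the largest number of final edges. Put $b=b_1+b_2$.

Once the seeds are chosen, $U$ has $O(((b_1+1)(b_2+1))^{t^2})$ possible shapes. If it has $e$ edges, then $e\le t\ell-b$, and it has $e-t$ non-terminal vertices. So the expected number of present tuples of a given shape is at most
\[
n^{e-t}p^e\le\Lambda^td^{-b}.
\]
By \eqref{eq:cut}, the weights at the first $b_1$ and the last $b_2$ levels have product at most $d^{\zeta tb}$. At all other levels, the $t$ paths pass through distinct vertices of degree two in $U$, whose attached pairs of trees are independent.

Suppose first that no factor $\Psi$ has two equal paths as its arguments. The factors then link the $t$ paths into cycles of length at least two, and the paths in a cycle share a seed. So there are at most $K^{t/2}$ choices of seeds.

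At each of the other levels except $i_0$, there are $t$ factors $W$. Each has independent arguments, and each attached pair of trees enters two factors. By Finner's inequality, their product has mean at most $Z^{t/2}$. Bounding $|\varsigma|$ by $1$, we see that these tuples contribute
\begin{equation}\label{eq:cycles}
O\big(K^{t/2}\Lambda^tZ^{t\ell/2}\big)\sum_{b_1,b_2\ge0}\big((b_1+1)(b_2+1)\big)^{t^2}d^{(\zeta t-1)(b_1+b_2)}=O(\cV^{t/2}).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} If $w\ne w'$, the two arguments of $\Psi$ are never equal. Thus $\E\Phi^{200}=O(\cV^{100})$, and Markov's inequality gives
\[
\E\kappa(w,w')=O(L^{-40})\le(\log n)^{-9}.
\]

Now let $w=w'$. For $t=1$, only the terms with $\gamma=\gamma'$ survive, so
\[
\E\Phi=(1+o(1))Kn^{\ell-1}(ps)^\ell\psi+o(1)=(1+o(1))\mu .
\]
For $t=2$, the paired tuples not covered by \eqref{eq:cycles} have the form $\Psi(\gamma,\gamma)\Psi(\tilde\gamma,\tilde\gamma)$. All their edges must lie in both graphs. Those with $b=0$ contribute at most $\mu^2$. By Lemma~\ref{lem:psi} and $Z_1\ge1$, the others contribute at most
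\[
O\big(K^2\Lambda^2s^{2\ell}Z_1^{2\ell}\big)\sum_{b\ge1}(b+1)(sd)^{-b}d^{2\zeta b}=o(\mu^2).
\]
Hence $\Var\Phi=o(\mu^2)+O(\cV)=o(\mu^2)$. Since $L^{1/5}\sqrt{\cV}=o(\mu)$, Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The path test}

Take $I=10$, and draw independent $\mathrm{Bernoulli}(p)$ variables $B_{w'}$, $w'\in V$. To test $(u,u')$, compute $\kappa$ in the graphs $G-u$ and $G'-u'$, and set
\[
\xi^i_w=\sum_{w'\in V'_i\setminus\{u'\}}\kappa(w,w')\,(G'_{u'w'}-B_{w'}).
\]
Accept if all ten vectors $\xi^i$ point to $u$.

\begin{proof}[Proof of Theorem~\ref{thm:path}]
\emph{Correct pairs.} Let $u'=u$. Then $\kappa$ is independent of the partitions and of the pairs containing $u$. Apply Proposition~\ref{prop:weak} to $V\setminus\{u\}$. With high probability,
\[
\sum_w\kappa(w,w)=n-o(n),\qquad \|\kappa\|_F^2\le n^2(\log n)^{-8}.
\]
Given this, with high probability every set $V_j\cap V'_i$ contains $(1+o(1))n/(10J)$ vertices $w$ with $\kappa(w,w)=1$. Condition on $\kappa$ and on the partitions.

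The left side of \eqref{eq:point} for $\xi^i$ has mean $(1+o(1))\sigma\rho n/(10J)$. Its terms with $w=w'$ have total variance $O(n/J)$. Its terms with $w\ne w'$ have total variance $O(\sigma^2\|\kappa\|_F^2)$. The ratio of the variance to the squared mean is therefore
\[
O\big(J/d+J^2(\log n)^{-8}\big)=o(1).
\]
Also $\E\|\xi^i\|_2^2\le2\sigma^2\|\kappa\|_F^2$, so with high probability $(\log n)\|\xi^i\|_2\le\sigma n/\log^2n=o(\sigma n/J)$. Thus \eqref{eq:point} holds with probability $1-o(1)$ for each $i$ and $j$. By Markov's inequality, $(u,u)$ is accepted with probability $1-o(1)$.

\emph{Wrong pairs.} Say that $w'$ \emph{uses} $u$ if $w'=u$, or if $u$ is within distance $R$ of a path from $w'$ to a seed. In $G'$, the number of such pairs $(w',u)$ is at most
\[
n+2K(\ell+1)(16d)^{\ell+R}\le n^{1.01}.
\]
So all but $o(n)$ vertices $u$ are used by at most $\sqrt n$ vertices.

Fix $u\ne u'$, and let $\mathcal A$ be the set of vertices that use $u$ in $G'-u'$. Deleting $u'$ creates no new uses, so $|\mathcal A|\le\sqrt n$ for the vertices $u$ just described. Call a class $V_i'$ \emph{clean} if $G'_{u'w'}=B_{w'}=0$ for all $w'\in V'_i\cap\mathcal A$. The set $\mathcal A$ is independent of the pairs containing $u'$, and the classes are disjoint. Hence
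\[
\Prob\{|\mathcal A|\le\sqrt n\text{ and no class is clean}\}\le(2p\sqrt n)^{10}\le n^{-4}.
\]

Define $\tilde\xi^i$ like $\xi^i$, but with $u$ also deleted from $G'$ and from the sum. This vector involves no pair containing $u$. By Lemma~\ref{lem:point}, it points to $u$ with probability at most $n^{-4}$. Deleting $u$ from $G'-u'$ does not change $\kappa(\cdot,w')$ when $w'\notin\mathcal A$. So $\xi^i=\tilde\xi^i$ whenever $V_i'$ is clean.

A union bound over $(u,u')$ shows that, with high probability, no wrong pair is accepted for any $u$ used by at most $\sqrt n$ vertices. Together with the first part, this shows that the test succeeds.
\end{proof}

\section{Construction of an exact matching}\label{s:exact}

We return to the original graphs. Recall that $s-p=\rho(1-p)$ is bounded below by a positive constant.

\begin{proof}[Proof of Proposition~\ref{prop:select}]
Fix $\gamma>0$, and let $g$ be a permutation with $fn$ fixed points. The number of edges of $G\cap G'$ within a given vertex set deviates from its mean by more than $\gamma nd$ with probability $e^{-\Omega(nd)}$. Since $d\to\infty$, we can take a union bound over all $2^n$ sets. So the pairs of fixed points contribute $f^2snd/2$ to the overlap, up to an error $\gamma nd+O(d)$. At most $n/2$ other pairs satisfy $g(e)=e$.

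Split the pairs with $g(e)\ne e$ into three classes so that $e$ and $g(e)$ always lie in different classes. Within a class, the products $G_eG'_{g(e)}$ are independent $\mathrm{Bernoulli}(p^2)$ variables. By Bennett's inequality, their sum exceeds its mean by $\gamma nd$ with probability at most
\[
\exp\big(-\tfrac12\gamma nd\log(1+2\gamma/p)\big).
\]
We have $d\log(1+2\gamma/p)/\log n\to\infty$, as one sees by treating $d\le\log^2n$ and $d>\log^2n$ separately. We can therefore take a union bound over all $n!$ permutations.

Letting $\gamma\to0$ slowly, we find that with high probability every $g$ satisfies
\[
sf^2-o(1)\le\frac{\text{overlap of }g}{nd/2}\le s-(s-p)(1-f^2)+o(1).
\]
If one member of the list has $f=1-o(1)$, then so does any member with at least as large an overlap.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
For a map $g:[n]\to[n]$, put
\[
S_g(u,u')=|\{w\in\cN_G(u):g(w)\in\cN_{G'}(u')\}|.
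\]
One round of the algorithm samples each vertex $w$ afresh with probability $\theta=\min(1,(\log n)^2/d)$. It computes $\hat S_g(u,u')$, defined as $1/\theta$ times the count above restricted to the sampled vertices. It then replaces each $g(u)$ by a maximizer of $\hat S_g(u,\cdot)$. Listing the pairs in $\cN_G(w)\times\cN_{G'}(g(w))$ for the sampled $w$ takes time $O(\theta nd^2)=O(nd\log^2n)$. We run $\lceil\log_2n\rceil$ rounds. Three facts hold with high probability.

First, there is a constant $\gamma>0$ such that
\[
S_{\rm id}(u,u)-S_{\rm id}(u,u')\ge5\gamma d\qquad\text{for all }u\ne u'.
\]
The two counts are $\mathrm{Binomial}(n-1,ps)$ and $\mathrm{Binomial}(n-2,p^2)$. If $d\ge\log^2n$, they are uniformly $sd+o(d)$ and $pd+o(d)$. If $d<\log^2n$, the second is always at most $2$, since $n^2(np^2)^3\to0$. In that case, \eqref{eq:IT} and Chernoff's inequality show that the first is always at least $\delta sd$, for some $\delta=\delta(\eps)>0$.

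Second, $|\hat S_g-S_g|\le\gamma d$ for all pairs in all rounds. This is trivial if $\theta=1$. Otherwise it follows from Bernstein's inequality, because $S_g\le8d$ and $\theta d=\log^2n$.

Third, there is a constant $\delta_0>0$ such that every set $E$ with $a:=|E|\le\delta_0n$ has the following property: at most $a/2$ vertices have $\gamma d$ or more neighbors in $E$. If this fails, some set $U$ of $t=\lceil a/2\rceil$ such vertices exists. Then at least $\gamma dt/2$ of the at most $ta$ pairs joining $U$ to $E$ are edges. For fixed $U$ and $E$, and small $\delta_0$, this has probability at most
\[
\Big(\frac{2ea}{\gamma n}\Big)^{\gamma dt/2}\le\Big(\frac{a}{en}\Big)^{\gamma da/8}.
\]
There are at most $(en/a)^{2a}$ choices of $(U,E)$, and the resulting sum over $a\ge1$ is $o(1)$.

Now let $E=\{w:g(w)\ne w\}$. For all $u$ and $u'$,
\[
|S_g(u,u')-S_{\rm id}(u,u')|\le|\cN_G(u)\cap E|.
\]
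By the first two facts, every vertex with fewer than $\gamma d$ neighbors in $E$ is matched correctly in the next round. By the third, each round at least halves $|E|$. No error remains after $\lceil\log_2n\rceil$ rounds.
\end{proof}

\end{document}
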